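# Intersection cohomology of character varieties of surface groups for arbitrary reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for the intersection E-polynomial of the $G$-character variety of a compact Riemann surface of genus at least two, for every connected reductive group $G$ and every connected component. It follows from a formula for the trace of Frobenius on each stalk of the intersection complex. That formula also holds for moduli spaces of $G$-Higgs bundles, and it determines the local intersection Poincaré polynomials of all the singularities.

## 1. Introduction

Fix a compact Riemann surface $C$ of genus $g\ge2$, a connected complex reductive group $G$ with connected centre $Z_G$, and a central element $z\in[G,G]$. The **Betti moduli space** is
$$M_B=X_B/\!/G,\qquad X_B=\Big\{(A_i,B_i)\in G^{2g}\ \Big|\ \prod_{i=1}^g[A_i,B_i]=z\Big\}.$$
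For $z=1$ this is the $G$-character variety of $C$. It is then homeomorphic to the **Dolbeault moduli space** $M_{\rm Dol}=X_{\rm Dol}/\!/G$, where $X_{\rm Dol}$ parametrises semistable $G$-Higgs bundles of degree zero framed at a point [Sim]. We write $X\to M$ for either quotient map. The dimension of $M$ is
$$D=(2g-2)\dim G+2\dim Z_G.$$

Mauri [Mau] computed the intersection E-polynomials and intersection Poincaré polynomials of $M$ for $G=\mathrm{GL}_2,\mathrm{SL}_2,\mathrm{PGL}_2$. The case $G=\mathrm{GL}_n$ follows from later work of Davison, Hennecart and Schlegel Mejia [DHS]. Our main result gives the intersection E-polynomial of $M_B$ with no restriction on the group. To our knowledge, it was not known for any simple group outside type A.

**Theorem 1.1 (Intersection E-polynomials).** *For all $G$ and $z$, the polynomial $IE(M_B)$ depends only on $q=uv$, and*
$$IE(M_B)=\frac{(-1)^{\dim Z_G}\,q^{D/2}}{|W|}\sum_{w\in W}\ \sum_{L\subseteq K}\mu_w(L,K)\,\Delta_K(q)\,\Delta_K(q^{-1})\sum_{s\in S_K^w}\varepsilon_K(s,w)\,\Omega_L(s,w),\tag{1.1}$$
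*where*

- *$W$ is the Weyl group of a maximal torus $T$;*
- *$L\subseteq K$ run over the lattice of $w$-stable Levi subgroups containing $T$, and $\mu_w$ is its Möbius function;*
- *$\Delta_K(t)=\det(t-w\mid X^*(K)\otimes\mathbb Q)$;*
- *the finite set $S_K^w$, the number $\varepsilon_K$ and the Laurent polynomial $\Omega_L$ are defined in §1.1 from the root datum and the degrees of unipotent characters.*

We construct no resolution of $M$. Instead we identify its intersection complex point by point over finite fields. Take $G$ split, and spread out $X\to M$ over a ring of algebraic integers with finitely many primes inverted. On the Dolbeault side we take $C$ defined over a number field.

**Theorem 1.2 (The intersection complex).** *For every residue field $\mathbb F_q$ of large characteristic, every finite extension of it, and every $x\in M(\mathbb F_q)$,*
$$\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Fr},\mathcal H^i_x(IC_M)\big)=\frac{q^{D/2}}{|G(\mathbb F_q)|}\sum_L c(L)\cdot\#\{\rho\in X_L(\mathbb F_q)\mid\rho\mapsto x\},$$
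$$c(L)=(-1)^{\dim Z_G}\,q^{-(g-1)\dim L}\sum_{K\supseteq L}\mu(L,K)\,\Delta_K(q^{-1}),$$
*where*

- *$L$ and $K$ run over the poset of all Levi subgroups defined over $\mathbb F_q$, and $\mu$ is its Möbius function;*
- *$X_L\subseteq X$ is the fixed locus of the connected centre $Z_L$ of $L$;*
- *$\Delta_K(t)=\det(t-\phi\mid X^*(K)\otimes\mathbb Q)$, where Frobenius acts on $X^*(K)$ as $q\phi$, so that $\Delta_K(q)=|Z_K(\mathbb F_q)|$.*

We do not obtain a closed formula for the global intersection Poincaré polynomial. Since $IH^*(M_{\rm Dol})$ is pure [Mau, §2.3], Theorem 1.2 reduces it to counting semistable Higgs bundles for the rational Levi subgroups of $G$. We do not know how to evaluate these counts for general $G$.

### 1.1 Notation

We set $IE(Y)=\sum(-1)^ih^{a,b}(IH^i_c(Y))u^av^b$. The complex $IC_Y$ is normalised to be the constant sheaf in degree $0$ on the smooth locus. A Levi subgroup is the centraliser of a torus, and $\mathfrak a_L=X^*(L)\otimes\mathbb Q$. The Lie algebras of $G,H,L$ are $\mathfrak g,\mathfrak h,\mathfrak l$. A superscript $F$ denotes the points fixed by a Frobenius map $F$, and we call $F$-stable objects rational.

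Let $\Lambda=X^*(T)$, so that $\Lambda_{\mathbb Q}/\Lambda$ is the torsion subgroup of the dual torus. For a Levi subgroup $L\supseteq T$ with roots $\Phi_L$ and Weyl group $W_L$, and for $s\in\Lambda_{\mathbb Q}$, put
$$\Phi_L(s)=\{\alpha\in\Phi_L\mid\langle s,\alpha^\vee\rangle\in\mathbb Z\},\qquad W_L(s)=\{v\in W_L\mid vs-s\in\Lambda\}.$$
Both depend only on $s$ modulo $\Lambda+\mathfrak a_L$.

- $S_K\subset\Lambda_{\mathbb Q}/(\Lambda+\mathfrak a_K)$ is the set of **quasi-isolated** classes, those for which the fixed space of $W_K(s)$ is $\mathfrak a_K$. Averaging over $W_K(s)$ shows that they are killed by $|W|$, so $S_K$ is finite. The subset fixed by $w$ is $S_K^w$.
- If $z\notin[K,K]$, then $\varepsilon_K(s,w)=0$. Otherwise $\varepsilon_K(s,w)=\lambda(z)$, for any $\lambda\in\Lambda$ congruent to $ws-s$ modulo $\mathfrak a_K$. For $z=1$ it equals $1$.
- Suppose that $w$ normalises $\Phi_L(s)$ and $W_L(s)$. Let $E$ be the connected centraliser of $s$ in the dual group of $L$, with the $\mathbb F_q$-structure twisted by $w$. Let $\Gamma$ be the group of $w$-fixed elements of $W_L(s)/W(\Phi_L(s))$. It permutes the unipotent characters $\chi$ of $E(\mathbb F_q)$, with stabilisers $\Gamma_\chi$. Set
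$$\Omega_L(s,w)=\sum_\chi|\Gamma_\chi|^{2g}\Big(q^{-\dim E/2}\,\frac{|E(\mathbb F_q)|}{\chi(1)}\Big)^{2g-2}.$$

The labels of unipotent characters, their degree polynomials and the action of $\Gamma$ are independent of $q$ [GeM, Chapter 4]. Hence $\Omega_L(s,w)$ is a Laurent polynomial in $q$.

### 1.2 Computations

**Corollary 1.3.** *The polynomial $IE(M_B)$ is palindromic for all $G$ and $z$.*

For the examples take $z=1$. Put $h=g-1$, $\tau=q+q^{-1}$, $a=\tau-2$, $b=\tau+2$, $[k]=q^{kh}+q^{-kh}$ and $\omega=(ab)^h[1]$. For $\mathrm{SL}_2$, formula (1.1) reads
$$q^{-3h}IE=\omega+\tfrac12(2^{2g}-\tau)a^h+\tfrac12(2^{2g}+\tau)b^h,$$
in agreement with [Mau, Theorem 1.4].

**Corollary 1.4.** *For $G=\mathrm{Sp}_4$,*
$$\begin{aligned}q^{-10h}IE={}&(ab\tau)^{2h}[4]+(2a\tau)^{2h}+(2b\tau)^{2h}+2(2ab)^{2h}+(ab)^{2h}\\&+2^{2g-1}\big((ab)^{2h}+(ab\tau^2)^h\big)[2]+\big((2^{2g-1}-\tau)a^h+(2^{2g-1}+\tau)b^h\big)\omega\\&+2^{2g-2}\tau(b^{2h}-a^{2h})+\tfrac18\tau(ba^{2h}+ab^{2h})+\tfrac12(1-\tau^2)(ab)^h+\tfrac14(\tau^2-2)\tau^{2h}.\end{aligned}$$
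*For $G=G_2$,*
$$\begin{aligned}q^{-14h}IE={}&\big(ab(\tau^2-1)\big)^{2h}[6]+2(3ab)^{2h}+2(3\tau^2-3)^{2h}\\&+(6a(\tau-1))^{2h}+(6b(\tau+1))^{2h}+(2a(\tau+1))^{2h}+(2b(\tau-1))^{2h}\\&+\big(a^2b(\tau+1)^2\big)^h[3]+(a(\tau+1))^{2h}+\omega^2+\big(\tau b^h-(\tau+1)a^h\big)\omega\\&+\tfrac1{12}\big((\tau b+4)a^{2h}+\tau ab^{2h}\big)+\tfrac12(2-\tau^2)(ab)^h+\tfrac16\big((\tau b-2)(\tau+1)^{2h}+\tau a(\tau-1)^{2h}\big).\end{aligned}$$
*The intersection Euler characteristics are*
$$I\chi(\mathrm{Sp}_4)=2^{8g-8}+2^{6g-5}+2^{2g-3},\qquad I\chi(G_2)=72^{2g-2}+2\cdot9^{2g-2}+8^{2g-2}+3^{2g-2}.$$

**Corollary 1.5.** *For every $x\in M$,*
$$\sum_i\dim\mathcal H^i_x(IC_M)\,t^i=t^Df_x(t^{-2}),$$
*where $f_x(q)$ is the polynomial given by the sum (4.4) over sufficiently divisible extension fields. At the trivial representation,*
$$f_x(q)=\frac{(-1)^{\dim Z_G}}{|G^F|}\sum_{L\subseteq K}\mu(L,K)\,q^{\dim Z_K}\Delta_K(q^{-1})\sum_{\xi\in\mathfrak l^F\text{ nilpotent}}q^{\,g\dim\mathfrak l^\xi}.$$

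For $\mathrm{SL}_2$ this gives $(1-t^{4g})/(1-t^4)$ at the trivial representation, as in [Mau, §3.4].

### 1.3 Outline and relation with other work

- In §2 we characterise the intersection complex by weights of stalks and costalks. The idea is that of Kazhdan and Lusztig [KL].
- In §3 we describe the singularities of $M$, following [GoM, Sim], and bound the dimension of their null cones.
- In §4 we prove Theorem 1.2. Counting points of a moment map fibre by Fourier transform is Hausel's method [Hau].

  Bu, Davison, Ibáñez Núñez, Kinjo and Pădurariu [BDIKP] decompose the Borel–Moore homology of the moduli stack into BPS cohomologies of Levi subgroups. For $\mathrm{GL}_n$, BPS cohomology is the free Lie algebra on intersection cohomology [DHS]. These two results suggested the coefficients $c(L)$, but the proof uses neither.
- In §5 we deduce Theorem 1.1 and its corollaries. Character sums were first applied to these spaces in [HRV], and Bridger and Kamgarpour [BK] counted points of the character *stack* for groups with connected centre. Generic punctured character varieties, in which every representation is irreducible, are treated in [Let, KNWG, Su].

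## 2. Preliminaries

### 2.1 A criterion for the intersection complex

Let $Y$ be a variety over a finite field, let $\mathbb F_q$ run over the finite extensions of that field, and fix $\overline{\mathbb Q}_\ell\simeq\mathbb C$. A **virtual complex** is a $\overline{\mathbb Q}_\ell$-linear combination of classes of mixed complexes on $Y$. It is determined by its trace function on the sets $Y(\mathbb F_q)$.

Call a function $\Theta$ on these sets **admissible** if $|G(\mathbb F_q)|\,\Theta$ is the trace function of a virtual complex $\mathcal K$. In that case put
$$\Theta^!(x)=|G(\mathbb F_q)|^{-1}\operatorname{tr}(\mathrm{Fr},i_x^!\mathcal K).$$
For a closed point $x$, both $\Theta(x)$ and $\Theta^!(x)$ are sequences indexed by the degree $n$ of $\mathbb F_q$ over the residue field of $x$. A sequence **has weights $>j$** if it is a finite sum $\sum c_i\alpha_i^n$, with the $\alpha_i$ Weil numbers of weight $>j$.

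**Lemma 2.1.** *Let $Y$ have pure even dimension $D$, let $Y^\circ$ be a dense, open, rationally smooth subset, and fix a finite stratification of $Y\smallsetminus Y^\circ$. Let $\Theta$ be admissible and equal to $q^{-D/2}$ on $Y^\circ$. Suppose that for each closed point $x\notin Y^\circ$ there is an integer $d$, at least the dimension of the stratum of $x$, such that*

1. *$\Theta(x)=o(q^{-d/2})$;*
2. *$\Theta^!(x)$ has weights $>d$.*

*Then $\Theta$ is the trace function of $IC_Y(D/2)$.*

*Proof.* Let $R$ be the difference of the two functions, and suppose $R\neq0$. In the closure of its support choose a smooth irreducible open subset $S$, of dimension $j$, which lies in one stratum and on which the virtual complex $|G(\mathbb F_q)|R$ is lisse. Then $R^!(x)=q^jR(x)$ and $d\ge j$ for $x\in S$.

Shrink $S$ so that $\mathcal H^i(IC_Y)|_S=0$ for $i\ge D-j$. By purity and self-duality [BBD], the stalks of $IC_Y(D/2)$ along $S$ have weights $<-j$ and its costalks have weights $>j$. Hence $R(x)=q^{-j}R^!(x)$ has weights $>-j$, and it is also $o(q^{-j/2})$. This forces $R=0$ on $S$, a contradiction. ∎

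### 2.2 Katz's theorem for intersection cohomology

**Lemma 2.2.** *Let $Y$ be quasi-projective over a number field, and let $P$ be a Laurent polynomial. Suppose that for almost all primes $\mathfrak p$ the alternating trace of $\mathrm{Fr}_{\mathfrak p}$ on $IH^*_c(Y)$ is $P(N\mathfrak p)$. Then $IE(Y)=P(uv)$.*

*Proof.* Perverse Nori motives have the four operations and weights, compatibly with the $\ell$-adic and Hodge realisations [IM, Tub]. So $IH^i_c(Y)$, with its Galois action and mixed Hodge structure, comes from a Nori motive. It is therefore a subquotient of a Tate twist of the cohomology of a pair of varieties. By the comparison theorem of $p$-adic Hodge theory, the Hodge numbers of each $\mathrm{Gr}^W_jIH^i_c(Y)$ are its Hodge–Tate multiplicities.

Write $P=\sum a_jt^j$. By Chebotarev's theorem, $\sum(-1)^i[IH^i_c(Y)]=\sum a_j[\mathbb Q_\ell(-j)]$ as virtual Galois modules. Now compare Hodge–Tate weights in each graded piece, as in Katz's appendix to [HRV]. ∎

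## 3. Singularities of $M$

### 3.1 Local models

Let $\rho\in X$ have closed orbit and image $x\in M$. Its stabiliser $H$ is reductive. Let $V=H^1(C,\mathfrak g_\rho)$ be the first cohomology of the adjoint local system or Higgs bundle. Cup product and an invariant form on $\mathfrak g$ make $V$ a symplectic $H$-module, with quadratic moment map $m\colon V\to\mathfrak h^*$. Put
$$\mathcal Q=m^{-1}(0),\qquad\mathcal N=\{v\in\mathcal Q\mid0\in\overline{Hv}\},\qquad d=\dim V^{H^0},$$
and let $r_H$ be the semisimple rank of $H^0$. We use three facts.

**(a)** *$V\simeq\mathfrak g^{\oplus(2g-2)}\oplus\mathfrak h^{\oplus2}$ as an $H$-module.* Indeed $H^0(C,\mathfrak g_\rho)\simeq H^2(C,\mathfrak g_\rho)\simeq\mathfrak h$, and we take the Euler characteristic of each isotypic component.

**(b)** *$V$ has the orthogonal summand $H^1(C)\otimes\mathfrak h$, on which $m$ is $\sum_{i=1}^g[\xi_i,\eta_i]$.* It comes from the trivial summand $\mathfrak h$ of $\mathfrak g_\rho$.

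**(c)** *If a torus $A$ fixes a point of $X$ or of $G\times^H\mathcal Q$, then so does $Z_L$, where $L$ is the centraliser of $A$.* A point of $X$ fixed by $A$ has its structure group reduced to $L$. For $G\times^H\mathcal Q$ we may assume $A\subseteq H$. Then $Z_L\subseteq H$ by the first case, and $V^A=V^{Z_L}$ by (a).

By (c), a maximal torus of $H$ is the connected centre of its centraliser in $G$.

If $Z_L\subseteq H$, write $V_L,\mathcal Q_L,\mathcal N_L$ for the fixed loci of $Z_L$. They are the objects attached to $\rho$ for the group $L$, with stabiliser $H\cap L$. For $\mathcal N_L$ this follows from Luna's theorem that $V_L/\!/(H\cap L)\to V/\!/H$ is finite [Lu2]. By (a),
$$\tfrac12\dim V_L=(g-1)\dim L+\dim(H\cap L).\tag{3.1}$$

Recall that an equivariant map is strongly étale if it is the base change of an étale map between the quotients.

**Proposition 3.1 (Local models).** *Suppose that $\rho$ is defined over a field $k$ of characteristic zero. Then there are, over $k$, an affine $H$-scheme $U$ with a rational fixed point $u$, and strongly étale maps*
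$$X\longleftarrow G\times^HU\longrightarrow G\times^H\mathcal Q$$
*sending $u$ to $\rho$ and to $0$. In large characteristic, every $x\in M(\mathbb F_q)$ lifts to a point $\rho\in X(\mathbb F_q)$ with such a diagram over $\mathbb F_q$.*

*Proof.* Take a Luna slice $Y$ through $\rho$, defined over $k$ [Lu1]. Over $\bar k$, the completion of $Y$ at $\rho$ is $H$-equivariantly isomorphic to that of $\mathcal Q$ at $0$; see [GoM] and [Sim, Theorem 10.4, Proposition 10.5]. This covers $z\ne1$ as well, since $X_B$ is finite étale over a union of components of $\operatorname{Hom}(\pi_1(C),G/\langle z\rangle)$.

In particular the completion carries an invariant vector field which vanishes at $\rho$ and has the identity as linear part. The existence of such a field is a linear condition, so it holds over $k$. Its eigenspaces identify the completion, over $k$, with that of the tangent cone $\mathcal Q$.

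Equivariant maps from $Y$ to $\mathcal Q$ form a functor of finite presentation over $Y/\!/H$. Artin approximation gives such a map over an étale neighbourhood with trivial residue extension, agreeing to first order with the formal isomorphism. It is étale at $u$. By Luna's fundamental lemma it is strongly étale after shrinking.

The closed orbits form a constructible subset of $X$. Apply the first part at its generic points, spread the diagrams out over dense open subsets, and repeat on the complement. After finitely many steps, and after discarding finitely many primes, the whole subset is covered. By Lang's theorem the closed orbit over $x\in M(\mathbb F_q)$ has a rational point. ∎

The orbit type stratum through $x$ has dimension $\dim V^H\le d$. We prove the remaining statements of this section in characteristic zero. They concern finitely many families, so they hold in large characteristic together with (a)–(c).

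### 3.2 The null cone

**Proposition 3.2.** *If $Z_L\subseteq H$, then $\dim\mathcal N_L\le\frac12(\dim V_L-d)-(g-1)r_H$.*

*Proof.* Choose a maximal torus $T_H\supseteq Z_L$ of $H$. By (b), $\dim V^{T_H}\ge d+2gr_H$. Since $r_{H\cap L}\le r_H$, it suffices to prove
$$\dim\mathcal N_L\le\tfrac12(\dim V_L-\dim V^{T_H})+r_{H\cap L}.$$
For this we may assume $L=G$.

By the Hilbert–Mumford criterion, $\mathcal N$ is a finite union of sets $H^0\cdot(V_+\cap\mathcal Q)$. Here $V_+$ is the sum of the positive weight spaces for a generic cocharacter of $T_H$, so $\dim V_+=\frac12(\dim V-\dim V^{T_H})$. The space $V_+$ is stable under a Borel subgroup of $H^0$. Let $\mathfrak n$ be its nilradical and $N=\dim\mathfrak n$. We must show that $V_+\cap\mathcal Q$ has codimension at least $N-r_H$ in $V_+$.

By (b) and $g\ge2$, we can write $V_+=\mathfrak n^4\oplus V'$ with
$$m=[\xi_1,\eta_1]+[\xi_2,\eta_2]+m(v').$$
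So it is enough to show that every fibre of the map $[\xi_1,\eta_1]+[\xi_2,\eta_2]$ on $\mathfrak n^4$ has dimension at most $3N+r_H$.

Let $r_H+2j$ be the smaller of the dimensions of the centralisers of $\xi_1$ and $\xi_2$ in $[\mathfrak h,\mathfrak h]$. A nilpotent orbit meets $\mathfrak n$ in half its dimension [Spa]. Hence the pairs $(\xi_1,\xi_2)$ with given $j$ form a set of dimension at most $2(N-j)$. For such a pair the map is linear in $(\eta_1,\eta_2)$, of rank at least $N-r_H-2j$. The total dimension is therefore at most
$$2(N-j)+(N+r_H+2j)=3N+r_H.\qquad∎$$

**Corollary 3.3.** *The open subset $M^\circ\subseteq M$ where $H^0=Z_G$ is dense. It has pure dimension $D$ and finite quotient singularities.*

*Proof.* On $M^\circ$ we have $\mathcal Q=V$ and $\dim V=D$, which gives the second claim.

The cone $\mathcal Q$ is cut out by $\dim H-\dim Z_G$ equations. So by (3.1) every component of $X$ has dimension at least $D/2+g\dim G$. By Proposition 3.2, the preimage in $X$ of the stratum through $x$ has dimension at most $d/2+g\dim G$.

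It remains to see that $d<D$ when $H^0\ne Z_G$. In that case the centraliser $L$ of $T_H$ is a proper Levi subgroup, and $d\le\dim V_L=(2g-2)\dim L+2\dim Z_L$. This is less than $D$, because $\dim G-\dim L\ge2(\dim Z_L-\dim Z_G)>0$. ∎

## 4. The intersection complex

For a $G$-variety $Y$ over $\mathbb F_q$, put $Y_L=Y^{Z_L}$ and
$$\Theta(Y)=|G^F|^{-1}\sum_Lc(L)\,|Y_L^F|.$$
Let $\Theta(x)$ be the value of $\Theta$ on the fibre of $X$ over $x$. Theorem 1.2 says that $x\mapsto\Theta(x)$ is the trace function of $IC_M(D/2)$. We check the hypotheses of Lemma 2.1.

### 4.1 Reduction to the local model

The number $c(L)$ is a Laurent polynomial in $q$ whose coefficients are class functions of the Frobenius element in $N_G(L)/L$. So $c$ is the trace function of a virtual local system on the variety of Levi subgroups. Pull it back to the variety of pairs $(L,\rho)$ with $\rho\in X_L$, and push it forward to $M$ with compact supports. This shows that $\Theta$ is admissible.

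The construction commutes with the base changes in Proposition 3.1. On $\mathcal Q/\!/H$ it gives complexes which are equivariant for the contracting $\mathbb G_m$-action. The costalk of such a complex at the vertex is its compactly supported cohomology [Bra]. Therefore
$$\Theta(x)=\Theta(G\times^H\mathcal N),\qquad\Theta^!(x)=\Theta(G\times^H\mathcal Q).\tag{4.1}$$

For an $H$-variety $Y$, Lang's theorem gives
$$\Theta(G\times^HY)=\operatorname*{mean}_{F}\ \frac1{|(H^0)^F|}\sum_{Z_L\subseteq H}c(L)\,|Y_L^F|.\tag{4.2}$$
The mean is over the twists of Frobenius by the elements of $\pi_0(H)$. The sum is over $F$-stable $L$, and $c(L)$ is computed with respect to $F$.

If $x\in M^\circ$, then $\mathcal N=\{0\}$ and only $L=G$ occurs. Thus $\Theta(x)=c(G)/(q-1)^{\dim Z_G}=q^{-D/2}$.

### 4.2 Stalks

**Proposition 4.1.** *If $x\notin M^\circ$, then $\Theta(x)=o(q^{-d/2})$.*

*Proof.* We estimate (4.2) for $Y=\mathcal N$ and each $F$. The subgroups $L$ with $Z_L\subseteq H$ form finitely many $H^0$-conjugacy classes, and $c(L)=O(q^{-(g-1)\dim L})$. By (3.1), the class of $L$ contributes $O(q^{\dim\mathcal N_L-\dim V_L/2})$. If $r_H>0$, Proposition 3.2 concludes the proof.

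Suppose then that $H^0$ is a torus. We have $H^0=Z_{L_0}$ for a proper Levi subgroup $L_0$, and the sum runs over $L\supseteq L_0$. For $L\subseteq K$, let $\mathrm{ch}(L,K)$ be the number of $F$-stable chambers cut out in $\mathfrak a_L\otimes\mathbb R$ by the roots of $K$. Equivalently, it counts the rational parabolic subgroups of $K$ with Levi factor $L$.

By (a), the non-zero weights of $H^0$ on $V_L$ are exactly the non-zero restrictions of the roots of $L$. So $\mathcal N_L$ is a union of distinct linear spaces of dimension $\frac12(\dim V_L-d)$, one for each chamber. By (3.1), up to $o(q^{-d/2})$ the sum equals
$$\pm q^{-d/2}\sum_{L\supseteq L_0}\mathrm{ch}(L_0,L)\sum_{K\supseteq L}\mu(L,K)\,\Delta_K(0).\tag{4.3}$$

Now $\Delta_K(0)=\det(-\phi\mid\mathfrak a_K)$ is the Lefschetz number of $\phi$ on the compactly supported cohomology of $\mathfrak a_K\otimes\mathbb R$, and also on that of any stable chamber in it. Decomposing $\mathfrak a_L\otimes\mathbb R$ into faces gives
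$$\Delta_L(0)=\sum_{K\supseteq L}\Delta_K(0)\,\mathrm{ch}(K,G).$$
By Möbius inversion, the inner sum in (4.3) is $\Delta_L(0)\,\mathrm{ch}(L,G)$.

The product $\mathrm{ch}(L_0,L)\,\mathrm{ch}(L,G)$ counts pairs consisting of a stable chamber $\sigma$ for $(L_0,G)$ and a stable face of $\sigma$ spanning $\mathfrak a_L\otimes\mathbb R$. Hence the double sum in (4.3) is the sum, over stable chambers $\sigma$, of the Lefschetz numbers on $H^*_c(\bar\sigma)$. Since $L_0\ne G$, the closed convex cone $\bar\sigma$ is not a linear space, so $H_c^*(\bar\sigma)=0$. ∎

### 4.3 Costalks

We first bound denominators. Let $p$ be the characteristic.

**Lemma 4.2.** *For $Y=G\times^H\mathcal Q$ there is an integer $N_0$ such that $N_0\,\Theta(Y)\in\mathbb Z[1/p]$ over every finite extension of the base field.*

*Proof.* For rational Levi subgroups $L'\subseteq K$ put
$$P_{L',K}(t)=\sum_{L'\subseteq L\subseteq K}\mu(L,K)\,t^{\,g\dim L}.$$
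By Möbius inversion, $P_{L',K}(q)$ counts the rational $g$-tuples in $\operatorname{Lie}K$ whose stabiliser in $Z_{L'}$ has identity component $Z_K$. The group $Z_{L'}^F/Z_K^F$ acts on these tuples with stabilisers of bounded order. The same root datum and twist define such groups over every finite field. So the rational function $\Delta_KP_{L',K}/\Delta_{L'}$ has bounded denominators at infinitely many integers, and is therefore a polynomial. As $\Delta_{L'}$ is monic, it divides $\Delta_KP_{L',K}$ in $\mathbb Z[t]$.

For a rational maximal torus $T'$ of $G$ and $y\in Y^F$, fact (c) gives a Levi subgroup $L'=L'(T',y)\supseteq T'$ such that $Z_{L'}$ is the connected stabiliser of $y$ in $T'$. For $L\supseteq T'$, we have $y\in Y_L$ exactly when $L\supseteq L'$. By Steinberg's theorem, $L$ contains $q^{\dim L-\dim T}$ rational maximal tori. Hence
$$\Theta(Y)=\pm\frac{q^{\dim T}}{|G^F|}\sum_{(T',y)}\ \sum_{K\supseteq L'}\Delta_K(q^{-1})\,P_{L',K}(q^{-1}).$$
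The inner sum lies in $\Delta_{L'}(q^{-1})\,\mathbb Z[1/p]=|Z_{L'}^F|\,\mathbb Z[1/p]$, and it is constant on the $G^F$-orbit of $(T',y)$. The stabiliser of $(T',y)$ in $G^F$ contains $Z_{L'}^F$ with bounded index. Summing orbit by orbit proves the lemma. ∎

**Proposition 4.3.** *If $x\notin M^\circ$, then $\Theta^!(x)$ has weights $>d$.*

*Proof.* **Step 1: Fourier transform.** Fix $F$ as in (4.2) and a non-trivial additive character $\psi$ of $\mathbb F_q$. In this proof all Levi subgroups are rational and satisfy $Z_L\subseteq H$. For $\xi\in(\mathfrak h\cap\mathfrak l)^F$ put
$$\gamma_L(\xi)=q^{-\dim V_L/2}\sum_{v\in V_L^F}\psi(\langle m(v),\xi\rangle).$$
The quadratic form $\langle m(\cdot),\xi\rangle$ has radical $V_L^\xi=\ker\xi$, and it has even rank by (a). So $\gamma_L(\xi)=\pm q^{\dim V_L^\xi/2}$. Orthogonality of characters and (3.1) give
$$I(L):=q^{-(g-1)\dim L}\,|\mathcal Q_L^F|=\sum_{\xi\in(\mathfrak h\cap\mathfrak l)^F}\gamma_L(\xi).$$
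Let $J(L)$ be the same sum restricted to nilpotent $\xi$.

**Step 2: Jordan decomposition.** Write $\xi=\xi_s+\xi_n$, and let $L'$ be the centraliser of $\xi_s$ in $L$. It is a Levi subgroup. It contains the centraliser of a maximal torus of $H$, so $Z_{L'}\subseteq H$.

Decompose $V_L=V_{L'}\oplus V''$, where $V''$ is the sum of the non-zero weight spaces of $Z_{L'}$. Then $\xi$ acts as $\xi_n$ on $V_{L'}$ and invertibly on $V''$. By (a), the weights on $V''$ have even multiplicities and come in opposite pairs. Hence $4$ divides $\dim V''$, and $\det(\xi|V'')=\det(\xi_s|V'')$ is a square in $\mathbb F_q$. The quadratic form on $V''$ is therefore split, and $\gamma_L(\xi)=\gamma_{L'}(\xi_n)$. Thus
$$I(L)=\sum_{L'\subseteq L}\#\{\xi_s\in(\operatorname{Lie}Z_{L'})^F\text{ with centraliser }L'\text{ in }L\}\cdot J(L').$$

Put $J'(K)=\sum_{L\subseteq K}\mu(L,K)J(L)$, so that $J(L')=\sum_{K\subseteq L'}J'(K)$. Substituting this gives $I(L)=\sum_{K\subseteq L}q^{\dim Z_K}J'(K)$. By Möbius inversion,
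$$\sum_{L\subseteq K}\mu(L,K)\,I(L)=q^{\dim Z_K}\sum_{L\subseteq K}\mu(L,K)\,J(L).$$
Inserting this in (4.1) and (4.2), we obtain
$$\Theta^!(x)=\operatorname*{mean}_F\ \frac1{|(H^0)^F|}\sum_{Z_L\subseteq H}c'(L)\sum_{\xi\in(\mathfrak h\cap\mathfrak l)^F\text{ nilpotent}}\gamma_L(\xi),\tag{4.4}$$
$$c'(L)=(-1)^{\dim Z_G}\sum_{K\supseteq L}\mu(L,K)\det(1-q\phi\mid\mathfrak a_K).$$
The polynomial $c'(L)$ vanishes at $q=0$ unless $L=G$.

**Step 3: order of vanishing.** The pairs $(L,\xi)$ in (4.4) form finitely many geometric $H^0$-orbits. Choose $n_0$ such that, over the extension of degree $n_0$, these orbits, their stabilisers, $\pi_0(H)$ and the quadratic forms are all defined and split. When the degree $n$ lies in a fixed class modulo $n_0$, the sum (4.4) is a fixed $\mathbb Q$-linear combination $f(q)$ of rational functions
$$c'(L)\,q^{\dim V_L^\xi/2}\big/\,|S^F|,\tag{4.5}$$
where $S$ is the connected centraliser of $\xi$ in $H\cap L$.

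Let $e=\dim([\mathfrak h,\mathfrak h]\cap\mathfrak l)^\xi$, so that $e\ge r_H$. The order of vanishing of $|S^F|$ at $q=0$ is the dimension of a maximal unipotent subgroup of $S$, which is at most $e$. By (b), $\dim V_L^\xi\ge d+2ge$. Hence (4.5) vanishes at $q=0$ to order at least
$$d/2+(g-1)e+\operatorname{ord}_0c'(L).$$
This exceeds $d/2$ unless $e=0$ and $L=G$. In that case $H^0$ is a torus and $\xi=0$, so $V_L^\xi=V$. Since $H^0\neq Z_G$, fact (a) gives $\dim V>d$. So $f$ always vanishes to order $>d/2$.

**Step 4: absence of poles.** As $f$ is regular at $0$, its values at large powers of $p$ are $p$-adically bounded. By Lemma 4.2 they then have bounded denominators, so $f$ is a polynomial. Thus on each class modulo $n_0$, the sequence $\Theta^!(x)$ is a polynomial in $q$ with all exponents $>d/2$. Such a sequence has weights $>d$. ∎

*Proof of Theorem 1.2.* Apply Lemma 2.1, using Corollary 3.3, §4.1, and Propositions 4.1 and 4.3. ∎

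## 5. Applications

### 5.1 The intersection E-polynomial

We use Lusztig's Jordan decomposition in the following form [Lus, Proposition 5.1]; see also [GeM, §2.6]. The irreducible characters of $L^F$ are partitioned into series, indexed by the rational semisimple classes $s$ of the dual group $L^*$. Let $E$ be the connected centraliser of $s$, and $\Gamma$ the group of rational components of its centraliser. Then:

- the series of $s$ maps onto the set of $\Gamma$-orbits of unipotent characters $\chi$ of $E^F$;
- over the orbit of $\chi$ lie $|\Gamma_\chi|$ characters, each of degree $|L^{*F}:E^F|_{p'}\,\chi(1)/|\Gamma_\chi|$;
- all characters in the series have the same central character, namely that of any character of a maximal torus dual to $s$.

*Proof of Theorem 1.1.* Work over the cyclotomic field of order $|W|\cdot\operatorname{ord}(z)$, so that $q\equiv1$ modulo this number. By Theorem 1.2 and the trace formula, the alternating trace of Frobenius on $IH^*_c(M_B)$ is $q^{D/2}\Theta(X_B)$. By Lemma 2.2, it suffices to show that this is the right side of (1.1).

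The rational conjugates of a split Levi subgroup $L$ are its twists $L_w$ by elements of $N_W(L)/W_L$. Grouping them in this way gives
$$\Theta(X_B)=\frac{(-1)^{\dim Z_G}}{|W|}\sum_{w\in W}\sum_{L\subseteq K}\mu_w(L,K)\,\Delta_K(q^{-1})\,\zeta(L,w),\tag{5.1}$$
where $\zeta(L,w)=q^{-(g-1)\dim L}\,|X_{L_w}^F|/|L_w^F|$. The variety $X_L$ is the Betti representation variety of $L$. So the Frobenius character formula gives
$$\zeta(L,w)=\sum_{\pi\in\operatorname{Irr}L_w^F}\frac{\pi(z)}{\pi(1)}\Big(q^{-\dim L/2}\,\frac{|L_w^F|}{\pi(1)}\Big)^{2g-2}.$$
By the Jordan decomposition, the series of $s$ contributes $|\Gamma|^{-1}\Omega_L$ times the value at $z$ of its central character.

The class of $s$ has $|L_w^{*F}|/(|E^F|\,|\Gamma|)$ elements. Moreover $|E^F|=\sum_{T'}|T'^F|$, where $T'$ runs over the rational maximal tori containing $s$. So the sum over classes becomes a sum over pairs $(T',s)$:
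$$\zeta(L,w)=\frac1{|W_L|}\sum_{w'\in W_Lw}\ \sum_{\substack{s\in\Lambda_{\mathbb Q}/\Lambda\\ qw's=s}}\big((qw'-1)s\big)(z)\cdot\Omega_L(s,w').$$
Here $(qw'-1)s\in\Lambda$ is computed from any lift of $s$, and it represents the character of the twisted torus dual to $s$.

The other factors in (5.1) depend only on the coset $W_Lw$, so we may drop the average over $w'$. For fixed $w$ and $K$, it remains to evaluate
$$\sum_{qws=s}\big((qw-1)s\big)(z)\sum_{L\subseteq K}\mu_w(L,K)\,\Omega_L(s,w).\tag{5.2}$$

The fixed space of $W_K(s)$ is $\mathfrak a_{K_s}$ for a $w$-stable Levi subgroup $K_s\subseteq K$. The data $\Phi_L(s)$ and $W_L(s)$ depend only on the meet of $L$ and $K_s$. By Weisner's theorem on Möbius functions of lattices, the inner sum in (5.2) vanishes unless $K_s=K$. Thus only quasi-isolated classes contribute. They are killed by $q-1$, so the contributing classes lie in $S_K^w$. The inner sum depends only on the class.

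Fix a class in $S_K^w$ and a lift $s_0$ with $|W|s_0\in\Lambda$. The class contains $\Delta_K(q)$ solutions $s=s_0+\nu$ of $qws=s$, with $\nu\in\mathfrak a_K$. For these,
$$(qw-1)s=(q-1)ws_0+(ws_0-s_0)+(qw-1)\nu$$
runs through a coset of $X^*(K)$ modulo $(qw-1)X^*(K)$.

If $z\notin[K,K]$, the values at $z$ add up to zero. Otherwise each value is $\varepsilon_K(s_0,w)$, because $(q-1)ws_0\in\operatorname{ord}(z)\Lambda$. Hence (5.2) equals
$$\Delta_K(q)\sum_{s\in S_K^w}\varepsilon_K(s,w)\sum_{L\subseteq K}\mu_w(L,K)\,\Omega_L(s,w).$$
Substituting this in (5.1) gives (1.1). ∎

*Proof of Corollary 1.3.* Let $N$ be the number of positive roots of $E$. Replacing $q$ by $q^{-1}$ multiplies $|E(\mathbb F_q)|$ by $\pm q^{-\dim E-N}$. It turns $\chi(1)$ into $q^{-N}\chi'(1)$, where $\chi'$ is the Alvis–Curtis dual of $\chi$ [GeM, §3.4]. Duality commutes with $\Gamma$. So $\Omega_L(s,w)$ is invariant under $q\mapsto q^{-1}$, and hence so is $q^{-D/2}IE(M_B)$. ∎

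*Proof of Corollary 1.4.* For $G_2$, the set $S_G$ consists of $0$, three involutions with centraliser of type $A_1\times A_1$, and two elements of order three with centraliser of type $A_2$. For $K\ne G$ we have $S_K=\{0\}$, and all the groups $\Gamma$ are trivial.

For $\mathrm{Sp}_4$, the dual group is $\mathrm{SO}_5$. The set $S_G$ consists of $0$, one element with centraliser $\mathrm O_4$, and two with centraliser $\mathrm{SO}_3\times\mathrm O_2$. Among the proper Levi subgroups, only those with dual $\mathrm{SO}_3\times\mathrm{GL}_1$ have a non-zero quasi-isolated class, with centraliser $\mathrm O_2\times\mathrm{GL}_1$.

Insert these data and the unipotent degrees [Car, §§13.8–13.9] in (1.1). The Euler characteristics are the values at $\tau=2$. ∎

*Proof of Corollary 1.5.* The local model $\mathcal Q/\!/H$ is a cone, so the stalk of $IC_M$ at $x$ is pure. By Theorem 1.2, the trace of Frobenius on the dual of this stalk, twisted by $D/2$, is (4.4). This gives the first claim.

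At the trivial representation, $H=G$ and $V_L=T^*(\mathfrak l^g)$. The quadratic forms are therefore split, and $\gamma_L(\xi)=q^{g\dim\mathfrak l^\xi}$. ∎

### 5.2 Connected components

Let $G^{\rm sc}$ be the simply connected cover of $[G,G]$. The components of the $G$-character variety are indexed by the elements $z\in\ker(G^{\rm sc}\to G)$ [Li]. Choose a central extension $\widetilde G\to G$ by a torus $S$, with $[\widetilde G,\widetilde G]=G^{\rm sc}$. Write $M_B(\widetilde G,z)$ for the Betti moduli space of the pair $(\widetilde G,z)$.

Both $M_B(\widetilde G,z)$ and the component indexed by $z$ are quotients of the product of $M_B(G^{\rm sc},z)$ with a torus. In both cases the quotient is by $A^{2g}$, where $A$ is the preimage of $Z_G$ in $G^{\rm sc}$. This finite group acts trivially on the cohomology of the torus. Hence the intersection E-polynomial of the component is
$$(q-1)^{-2g\dim S}\,IE\big(M_B(\widetilde G,z)\big),$$
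which is given by (1.1). For $\widetilde G=\mathrm{GL}_2$ and $z=1$, this is the $\mathrm{PGL}_2$ formula of [Mau, Theorem 1.4].

## References

- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BDIKP] C. Bu, B. Davison, A. Ibáñez Núñez, T. Kinjo, T. Pădurariu, *Cohomology of symmetric stacks*, arXiv:2502.04253.
- [BK] N. Bridger, M. Kamgarpour, *Character stacks are PORC count*, arXiv:2203.04521.
- [Bra] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
- [Car] R. Carter, *Finite groups of Lie type*, Wiley, 1985.
- [DHS] B. Davison, L. Hennecart, S. Schlegel Mejia, *BPS Lie algebras for totally negative 2-Calabi–Yau categories and nonabelian Hodge theory for stacks*, arXiv:2212.07668.
- [GeM] M. Geck, G. Malle, *The character theory of finite groups of Lie type*, Cambridge University Press, 2020.
- [GoM] W. Goldman, J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHÉS 67 (1988).
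- [Hau] T. Hausel, *Betti numbers of holomorphic symplectic quotients via arithmetic Fourier transform*, Proc. Natl. Acad. Sci. USA 103 (2006).
- [HRV] T. Hausel, F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, with an appendix by N. Katz, Invent. Math. 174 (2008).
- [IM] F. Ivorra, S. Morel, *The four operations on perverse motives*, arXiv:1901.02096.
- [KL] D. Kazhdan, G. Lusztig, *Schubert varieties and Poincaré duality*, Proc. Sympos. Pure Math. 36 (1980).
- [KNWG] M. Kamgarpour, G. Nam, B. Whitbread, S. Giannini, *Counting points on generic character varieties*, arXiv:2409.04735.
- [Let] E. Letellier, *Character varieties with Zariski closures of $GL_n$-conjugacy classes at punctures*, arXiv:1309.7662.
- [Li] J. Li, *The space of surface group representations*, Manuscripta Math. 78 (1993).
- [Lu1] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).
- [Lu2] D. Luna, *Adhérences d'orbite et invariants*, Invent. Math. 29 (1975).
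- [Lus] G. Lusztig, *On the representations of reductive groups with disconnected centre*, Astérisque 168 (1988).
- [Mau] M. Mauri, *Intersection cohomology of rank two character varieties of surface groups*, arXiv:2101.04628.
- [Sim] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).
- [Spa] N. Spaltenstein, *On the fixed point set of a unipotent element on the variety of Borel subgroups*, Topology 16 (1977).
- [Su] T. Su, *The P=W conjecture for reductive groups*, arXiv:2611.39492.
- [Tub] S. Tubach, *On the Nori and Hodge realisations of Voevodsky motives*, arXiv:2309.11999.
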